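\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hac}{\mathcal{H}_{\rm ac}}
\newcommand{\one}{\mathbf{1}}

\title[Ballistic transport and chains of RKHS]{Ballistic transport on the absolutely continuous spectrum via chains of reproducing kernel Hilbert spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We locate, at every large time, the wave packets in the absolutely continuous subspace of an arbitrary half-line Jacobi matrix or Schr\"odinger operator. It follows that absolutely continuous spectrum produces ballistic transport without time averaging, for all Jacobi matrices and all one-dimensional potentials bounded below. For bounded Jacobi matrices, the asymptotic velocity exists on that subspace whenever the density of states exists. This includes every almost periodic Jacobi matrix.
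\end{abstract}
\maketitle

\section{Introduction}

A Jacobi matrix or a one-dimensional Schr\"odinger operator $H$ gives rise to the wave packets $e^{-itH}f$. Those with $f$ in the absolutely continuous subspace $\Hac$ are expected to move ballistically, that is, to be at a distance of order $t$ from the origin. The bound of Guarneri, Combes and Last \cite{Gu,Co,La} confirms this after an average over time. An average does not exclude that the packet gathers near the origin again along a sequence of times. With $X$ denoting the position operator, two problems therefore remain; see \cite{DLY,GK,DMY} for background.
\begin{enumerate}
\item[(P1)] Is $\liminf_{t\to\infty}t^{-1}\Vert Xe^{-itH}f\Vert>0$ for every nonzero $f\in\Hac$?
\item[(P2)] When does the asymptotic velocity $\lim_{t\to\infty}t^{-1}e^{itH}Xe^{-itH}$ exist on $\Hac$, and what is it?
\end{enumerate}

The main test case has been that of almost periodic coefficients. There the known answers depend on fast periodic approximation or on reducibility of the transfer matrix cocycle, which supply substitutes for Bloch waves. Such tools are not available in general. Even an ergodic operator can have unbounded eigenfunctions on its absolutely continuous spectrum \cite{Av}.

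We answer (P1) affirmatively for all Jacobi matrices and all potentials bounded below. We answer (P2) for bounded Jacobi matrices, by a condition that is necessary and sufficient on the half-line. Both answers come from one law of motion, which needs no assumption on the coefficients.
\medskip

Our construction resembles one of Suzuki \cite{Su}. He encodes a chain of reproducing kernel Hilbert spaces by a unimodular function and the conjugation it defines, and he labels the members of the chain by the variable dual to the spectral one. In a dynamical problem that variable is time. The states supported in $[0,L]$ form a chain, but it is labelled by distance. We relabel it by a time $\tau(L,E)$ that depends on the energy $E$. In the new parameter the chain is generated by one unimodular function, and near $E$ it approaches the simplest of Suzuki's chains. This suggests that the part of a packet with energy $E$ lies in $[0,L]$ exactly when $t<\tau(L,E)$. The main work is to prove this for all energies at once, because about $t$ energy windows contribute and their errors could add coherently.
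\medskip

Section \ref{section_2} contains the statements and the comparison with earlier work, and Section \ref{section_3} contains examples. Proposition \ref{prop_2_1} is proved in Section \ref{section_4}, Theorem \ref{thm_2_1} in Section \ref{section_5}, and Theorems \ref{thm_2_2} and \ref{thm_2_3} in Section \ref{section_6}. Section \ref{section_7} shows that the hypothesis of Theorem \ref{thm_2_3} is necessary.

\section{Results}\label{section_2}

Unless the whole line is mentioned, $H$ acts in $\mathcal H=L^2(\mathbb X,dy)$ by an expression $\ell$ of one of the following types:
\begin{enumerate}
\item[(J)] $\mathbb X=\{1,2,\dots\}$ with counting measure, and
\[
(\ell u)(n)=a_{n-1}u(n-1)+b_nu(n)+a_nu(n+1),\qquad a_n>0,\quad b_n\in\R,\quad a_0=1;
\]
\item[(S)] $\mathbb X=(0,\infty)$ with Lebesgue measure, and $\ell u=-u''+Vu$ with real $V\in L^1_{\rm loc}[0,\infty)$.
\end{enumerate}
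We impose $u(0)=0$ and assume the limit point case at infinity. We write $X$ for multiplication by $y$, $P_L$ for multiplication by $\one_{\{|y|\le L\}}$, and $\nu_f$ for the spectral measure of $f$. Only $t\to+\infty$ is considered, since complex conjugation reverses time.

\subsection{Construction of the chain and its clock}\label{section_2_1}

The initial data of a solution are $(u(0),u(1))$ in case (J) and $(u(0),u'(0))$ in case (S). Let $p(y,z)$ solve $\ell u=zu$ with initial data $(0,1)$. Let $q(y,z)$ solve it with initial data $(-1,0)$ in case (J) and $(1,0)$ in case (S).

We use the following facts from Weyl theory \cite{Te1,Te2}. For $z\notin\R$ there is a unique $m(z)$ such that $\psi(\cdot,z)=q+m(z)p$ is in $\mathcal H$, and
\begin{equation}\label{c_201}
\Im m(z)=\Im z\,\Vert\psi(\cdot,z)\Vert^2 .
\end{equation}
The transform $\hat f(E)=\int f(y)p(y,E)\,dy$ is unitary from $\mathcal H$ onto $L^2(\mu)$, where $\mu$ is the measure in the Herglotz representation of $m$. It turns $H$ into multiplication by $E$.

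Let $\Sigma$ be the set of real $E$ at which $m$ has a finite non-tangential limit $m(E)$ from $\C_+$ with $\pi w(E):=\Im m(E)>0$. Put $w=0$ off $\Sigma$. Then $\mu_{\rm ac}=w\,dE$, and $\Hac$ is the range of $\one_\Sigma(H)$. After removing a null set, we assume that $\Sigma$ is Borel and consists of Lebesgue points of $w$.

For $E\in\Sigma$, we define
\begin{equation}\label{c_202}
\phi(y)=\frac{q(y,E)+m(E)p(y,E)}{\sqrt{2\pi w(E)}},\qquad
\tau(L,E)=\int_{y\le L}|\phi(y)|^2\,dy .
\end{equation}
The solutions $\phi$ and $\bar\phi$ are independent, so $\phi$ has no zeros. The limit point assumption gives $\tau(L,E)\to\infty$ as $L\to\infty$. We call $\tau$ the \emph{clock}. It is the mass of the outgoing wave divided by its current.

For $s>0$, put
\[
y(s)=\min\{y\mid\tau(y,E)\ge s\},\qquad u^\flat(s)=\frac{u(y(s))}{\phi(y(s))}.
\]
Then $u\mapsto u^\flat$ is an isometry from $\mathcal H$ into $L^2((0,\infty),ds)$. It carries complex conjugation to the conjugation $g\mapsto\kappa\bar g$, where
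\[
\kappa(s)=\overline{\phi(y(s))}\big/\phi(y(s)),\qquad |\kappa(s)|=1 .
\]
This unimodular function defines the canonical system
\begin{equation}\label{c_203}
\frac{d}{ds}\begin{bmatrix}\alpha\\ \beta\end{bmatrix}
=i\zeta\begin{bmatrix}1&0\\0&-1\end{bmatrix}
\begin{bmatrix}1&\kappa\\ \bar\kappa&1\end{bmatrix}
\begin{bmatrix}\alpha\\ \beta\end{bmatrix},\qquad \zeta\in\C .
\end{equation}
The transforms of the elements of $P_L\mathcal H$ form a chain of Hilbert spaces of entire functions, with reproducing kernels
\[
K_L(z,z')=\int_{y\le L}p(y,z)\overline{p(y,z')}\,dy .
\]
The next proposition shows that $\kappa$ generates this chain. It is known in substance (see Section \ref{section_2_5}).

\begin{proposition}\label{prop_2_1}
Let $E\in\Sigma$.
\begin{enumerate}
\item[(1)] Suppose that $\ell u=(E+\zeta)u$ and that $u$ has the initial data of $\alpha_0\phi+\beta_0\bar\phi$. Then $u^\flat=\alpha+\kappa\beta$, where $(\alpha,\beta)$ solves \eqref{c_203} with initial value $(\alpha_0,\beta_0)$.
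\item[(2)] For $u=p(\cdot,E+\zeta)$ and $s=\tau(L,E)$,
\[
K_L(E+\zeta,E+\zeta')=\frac{\alpha(s,\zeta)\overline{\alpha(s,\zeta')}-\beta(s,\zeta)\overline{\beta(s,\zeta')}}{i(\zeta-\overline{\zeta'})}.
\]
\item[(3)] As $T\to\infty$, $\kappa(T\,\cdot)\to0$ weak-$*$ in $L^\infty(0,\infty)$. The fundamental matrix of \eqref{c_203} at $(s,\zeta)=(T\sigma,\xi/T)$ tends to ${\rm diag}(e^{i\xi\sigma},e^{-i\xi\sigma})$, locally uniformly in $(\sigma,\xi)$.
\item[(4)] $\tau(y(s),E)/s\to1$ as $s\to\infty$, and $\pi w(E)K_L(E,E)/\tau(L,E)\to1$ as $L\to\infty$.
\end{enumerate}
\end{proposition}

\subsection{The law of motion}\label{section_2_2}

Given $0<\delta<1$, $L\ge0$ and $t>0$, divide $\Sigma$ into
\[
\Sigma_+=\{E\mid\tau(L,E)\ge(1+\delta)t\},\qquad
\Sigma_-=\{E\mid\tau(L,E)\le(1-\delta)t\},
\]
and the remaining set $\Sigma_0$. For $f\in\Hac$, write $f=f_++f_-+f_0$ for the corresponding spectral decomposition.

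\begin{theorem}\label{thm_2_1}
Let $H$ be of type (J) or (S), let $f\in\Hac$, and let $0<\delta<1$. Then, as $t\to\infty$ and uniformly in $L$,
\begin{equation}\label{c_204}
\Vert f_+\Vert^2-o(1)\le\Vert P_Le^{-itH}f\Vert^2\le\Vert f_+\Vert^2+\Vert f_0\Vert^2+o(1),
\end{equation}
\begin{equation}\label{c_205}
\Vert P_Le^{-itH}f-e^{-itH}f_+\Vert\le2\Vert f_0\Vert+o(1).
\end{equation}
\end{theorem}

Thus the component of energy $E$ passes the point $L$ at time $(1+o(1))\tau(L,E)$ and does not come back.

\subsection{Specialization to ballistic transport}\label{section_2_3}

We now also admit operators on $\Z$ or $\R$ that are in the limit point case at both ends. Their restrictions to the two half-lines are denoted by $H_\pm$. The following theorem answers (P1).

\begin{theorem}\label{thm_2_2}
Let $H$ be a Jacobi matrix, or a Schr\"odinger operator with $V$ bounded below, on the half-line or on the line.
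\begin{enumerate}
\item[(1)] For every $f\in\Hac$,
\[
\lim_{v\to0+}\limsup_{t\to\infty}\Vert P_{vt}e^{-itH}f\Vert=0 .
\]
For a Jacobi matrix with $d\in\{1,2\}$ ends and every $v>0$,
\begin{equation}\label{c_206}
\limsup_{t\to\infty}\Vert P_{vt}e^{-itH}f\Vert^2\le\sup\{\nu_f(S)\mid |S|\le\pi dv\}.
\end{equation}
\item[(2)] If $f\in\mathcal H$ is not orthogonal to $\Hac$, then for every $r>0$
\[
\liminf_{t\to\infty}t^{-r}\Vert\,|X|^re^{-itH}f\Vert>0 .
\]
\end{enumerate}
\end{theorem}

For (P2), let $H$ be a bounded half-line Jacobi matrix. Let $N_n$ be the normalized eigenvalue counting measure of its upper left $n\times n$ block. For a measure $N$, let $N'$ be the density of its absolutely continuous part. We introduce the condition
\begin{enumerate}
\item[(D)] all weak limit points $N$ of $(N_n)$ have the same density $N'=\rho$ almost everywhere on $\Sigma$.
\end{enumerate}
It holds whenever the density of states $\lim N_n$ exists.

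\begin{theorem}\label{thm_2_3}
Let $H$ be a bounded Jacobi matrix. Suppose that $H$ acts on the half-line and satisfies (D), or that it acts on the line and both $H_\pm$ satisfy (D). Put $X(t)=e^{itH}Xe^{-itH}$. Then there is a bounded injective self-adjoint operator $Q$ on $\Hac$, commuting with $H$, such that
\begin{enumerate}
\item[(1)] $g(X(t)/t)f\to g(Q)f$ for all $f\in\Hac$ and $g\in C_c(\R)$;
\item[(2)] $t^{-1}X(t)f\to Qf$ for all $f\in\Hac\cap{\rm dom}\,X$;
\item[(3)] $Q=(\pi\rho(H))^{-1}$ on the half-line, and $|Q|=(\pi\rho(H))^{-1}$ on the line if the same $\rho$ serves for $H_+$ and $H_-$.
\end{enumerate}
\end{theorem}

\subsection{Comparison with Suzuki's method}\label{section_2_4}

In \cite{Su}, a unimodular function $u$ of the spectral variable defines a conjugation $\mathsf K_u$ on $L^2$ of the dual variable. The chain consists of the invariant subspaces
\[
\mathcal V_t(u)=L^2(t,\infty)\cap\mathsf K_uL^2(t,\infty),
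\]
and its kernels come from a first-order system. For $u=1$ we have $\mathcal V_{-\tau}(1)=L^2(-\tau,\tau)$. A function concentrated near time $t>0$ lies in this space if $t<\tau$ and is orthogonal to it if $t>\tau$. Theorem \ref{thm_2_1} extends this dichotomy to an arbitrary chain of type (J) or (S), with $\tau=\tau(L,E)$.

Suzuki works with a single function $u$, subject to several hypotheses. For a general $H$ we have no such function. We instead attach a unimodular function to each energy, and it lives on the time axis. Part (2) of Proposition \ref{prop_2_1} is the counterpart of his kernel formula. Our point of view resembles that of \cite{Su}, but we use none of its theorems.

\subsection{Comparison with previous work}\label{section_2_5}

The general bounds in \cite{Gu,Co,La} are time-averaged. So are those of Killip--Kiselev--Last \cite{KKL}, who relate time scales to norms of solutions up to constant factors. Theorem \ref{thm_2_1} is an exact and unaveraged relation of that kind on $\Hac$.

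The asymptotic velocity was obtained for periodic operators by Asch--Knauf \cite{AK} and Damanik--Lukic--Yessen \cite{DLY}. Fillman \cite{Fi} treated limit-periodic operators with exponentially good periodic approximants. In the quasi-periodic case, Zhao \cite{Zh} proved linear growth of the second-moment norm for small analytic potentials. Zhang--Zhao \cite{ZZ} proved that the unaveraged transport exponents equal one for analytic one-frequency potentials with purely absolutely continuous spectrum. Kachkovskiy \cite{Ka} and Ge--Kachkovskiy \cite{GK} constructed the velocity under reducibility hypotheses, and the formula for it in terms of the density of states appears in that setting. For the wave equation of a string in the Szeg\H{o} class, traveling waves were obtained by Bessonov--Denisov \cite{BD}. To our knowledge, no unaveraged ballistic bound was known for general coefficients.

Parts (3) and (4) of Proposition \ref{prop_2_1} are a form of the universality theorem of Eichinger--Luki\'c--Simanek \cite{ELS}, and the rescaling in our proof is theirs. We finish that proof with Liouville's theorem, in the spirit of Breimesser--Pearson \cite{BP}. Variation of constants is used as in Jitomirskaya--Last \cite{JL}. Proposition \ref{prop_6_1} extends asymptotics of Christoffel functions from \cite{MNT,Si,ALS}, and its last step follows Simon \cite{Si}.

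Our theorems give no rate of convergence. They do not describe the motion of the singular continuous part, and they do not cover strips or higher dimensions.

\section{Examples}\label{section_3}

\subsection{The free operator}
For $V=0$ and $E=k^2$ with $k>0$, we have $\phi(y)=e^{iky}/\sqrt{2k}$ and $\kappa(s)=e^{-4ik^2s}$. The clock is $\tau(L,E)=L/(2k)$, the classical time of flight.

\subsection{Ergodic and almost periodic Jacobi matrices}
The moments of $N_n$ are Birkhoff averages up to $O(1/n)$. For a bounded ergodic family, $N_n$ therefore converges on both half-lines to the density of states $N$, for almost every member. If the system is uniquely ergodic and the coefficients are continuous, this holds for every member.

Hence Theorem \ref{thm_2_3} applies to \emph{every} almost periodic Jacobi matrix, with $|Q|=(\pi N'(H))^{-1}$. If the spectrum is purely absolutely continuous, then $t^{-1}X(t)f\to Qf\ne0$ for all nonzero $f\in{\rm dom}\,X$. No smoothness or arithmetic condition is needed.

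\subsection{Decaying perturbations}
A change of the coefficients that tends to zero does not affect the limit points of $(N_n)$. In particular, if $a_n\to1$ and $b_n\to0$ at any rate, then $Q=\sqrt{4-H^2}$ on $\Hac$.

\subsection{Ballistic motion without a velocity}
Let $a_n=1$ and $b_n=\frac12\cos(\log n)$. By Stolz \cite{St}, all solutions are bounded for $|E|<3/2$, so $\Sigma$ contains almost all such $E$. Along $n=\lfloor e^{\theta+2\pi j}\rfloor$, a computation of moments shows that $N_n$ converges. On this interval the limit has density
\[
\rho_\theta(E)=\int_0^\infty e^{-r}h_E(\theta-r)\,dr,\qquad
h_E(\theta)=\frac1{\pi\sqrt{4-(E-\frac12\cos\theta)^2}} .
\]
Since $\partial_\theta\rho_\theta+\rho_\theta=h_E(\theta)$, the density depends on $\theta$, and (D) fails. Theorem \ref{thm_2_2} applies, but by Proposition \ref{prop_7_1} there is no asymptotic velocity.

\section{Proof of Proposition \ref{prop_2_1}}\label{section_4}

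We fix $E\in\Sigma$ and write $w=w(E)$.

\subsection{Proof of (1) and (2)}

By \eqref{c_202},
\begin{equation}\label{c_401}
p(\cdot,E)=\frac{\phi-\bar\phi}{i\sqrt{2\pi w}} .
\end{equation}
In both cases (J) and (S), the solution of $(\ell-E)u=h$ with the initial data of $\alpha_0\phi+\beta_0\bar\phi$ is
\[
u(y)=\alpha_0\phi(y)+\beta_0\overline{\phi(y)}+\int_{y'\le y}\big(q(y,E)p(y',E)-p(y,E)q(y',E)\big)h(y')\,dy' .
\]
By \eqref{c_401}, the kernel equals $i\phi(y)\overline{\phi(y')}-i\overline{\phi(y)}\phi(y')$. Changing the variable to $s$, we obtain
\begin{equation}\label{c_402}
u^\flat=\alpha+\kappa\beta,\qquad
\alpha(s)=\alpha_0+i\int_0^sh^\flat,\qquad
\beta(s)=\beta_0-i\int_0^s\bar\kappa h^\flat .
\end{equation}
In case (J), this is first obtained at $s=\tau(n,E)$. It extends to the step $(\tau(n-1,E),\tau(n,E)]$, because $u^\flat$ and $\kappa$ are constant there and $(\alpha+\kappa\beta)'=0$. Taking $h=\zeta u$ proves (1).

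For two solutions of \eqref{c_203} with parameters $\zeta_1$ and $\zeta_2$, differentiation gives
\begin{equation}\label{c_403}
(\alpha_1\bar\alpha_2-\beta_1\bar\beta_2)'=i(\zeta_1-\bar\zeta_2)(\alpha_1+\kappa\beta_1)\overline{(\alpha_2+\kappa\beta_2)} .
\end{equation}
For $u=p$ we have $\beta_0=-\alpha_0$ by \eqref{c_401}. Integrating \eqref{c_403} proves (2). \hfill$\Box$

\subsection{Proof of (3) and (4)}

Let $(A,B)(s,\zeta)$ be the solution of \eqref{c_203} with initial value $(1,0)$. By \eqref{c_403},
\begin{equation}\label{c_404}
|A|^2-|B|^2\ge1\qquad\text{for }\Im\zeta\le0 .
\end{equation}
For $z=E+\zeta\in\C_+$, the Weyl solution $\psi(\cdot,z)$ corresponds to
\[
\alpha_0=\frac{m(z)-\overline{m(E)}}{i\sqrt{2\pi w}},\qquad
\beta_0=\frac{m(E)-m(z)}{i\sqrt{2\pi w}},\qquad
|\alpha_0|^2-|\beta_0|^2=2\Im m(z).
\]
By \eqref{c_403} and \eqref{c_201}, it satisfies
\begin{equation}\label{c_406}
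|\alpha(s)|^2-|\beta(s)|^2=2\Im z\int_s^\infty|\psi^\flat|^2\ge0 .
\end{equation}

Let $T_j\to\infty$ be any sequence along which $\kappa(T_j\,\cdot)$ has a weak-$*$ limit $\kappa_\infty$. The substitution $(s,\zeta)=(T_j\sigma,\xi/T_j)$ turns \eqref{c_203} into the same system with coefficient $\kappa(T_j\,\cdot)$ and parameter $\xi$. By Gronwall's inequality, the Arzel\`a--Ascoli theorem and uniqueness, solutions with convergent initial values converge to solutions of the system with coefficient $\kappa_\infty$. The convergence is locally uniform in $(\sigma,\xi)$. Let $(A_\infty,B_\infty)$ be the limiting solution with initial value $(1,0)$. It is entire in $\xi$ and never equals $(0,0)$.

For $\Im\xi\le0$, \eqref{c_404} gives $|B_\infty|\le|A_\infty|$. For $\Im\xi>0$, the point $z=E+\xi/T_j$ tends to $E$ non-tangentially, so $\beta_0/\alpha_0\to0$ for the Weyl solution. Dividing that solution by $\alpha_0$ and using \eqref{c_406}, we again get $|B_\infty|\le|A_\infty|$.

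Hence $B_\infty/A_\infty$ is a bounded entire function of $\xi$, and it vanishes at $\xi=0$. It follows that $B_\infty=0$, and so
\[
0=\partial_\xi B_\infty(\sigma,0)=-i\int_0^\sigma\overline{\kappa_\infty}\qquad\text{for all }\sigma .
\]
Thus $\kappa_\infty=0$, which proves (3).

In particular, $\int_0^T\kappa=o(T)$. In case (J), $\kappa$ is a unimodular constant on each step. Therefore $\tau(n,E)-\tau(n-1,E)=o(\tau(n,E))$, which gives the first claim of (4). In case (S), that claim is trivial. Finally, \eqref{c_401} gives $\pi w\,p(y,E)^2=|\phi|^2-\Re(\phi^2)$. With $\tau=\tau(L,E)$, we get
\[
\pi wK_L(E,E)=\tau-\Re\int_0^\tau\kappa=(1+o(1))\tau . \tag*{$\Box$}
\]

\section{Proof of Theorem \ref{thm_2_1}}\label{section_5}

\subsection{Auxiliary results}

Put $\mathsf Ff=\sqrt w\,\hat f|_\Sigma$. The map $\mathsf F$ is unitary from $\Hac$ onto $L^2(\Sigma,dE)$ and vanishes on $\Hac^\perp$. Fix an even function $\chi\in C_c^\infty(-\delta,\delta)$ with $0\le\chi\le1=\chi(0)$, and put
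\[
k(\xi)=\frac1{2\pi}\int\chi(\sigma)e^{-i\xi\sigma}\,d\sigma .
\]
Then $k$ is a real Schwartz function, and $\Vert\chi\Vert_2^2=2\pi\Vert k\Vert_2^2$. For $E\in\Sigma$ and $t>0$, define $\Gamma_{E,t}\in\Hac$ by
\[
(\mathsf F\Gamma_{E,t})(E')=e^{-itE'}\,t\,k(t(E'-E)),\qquad E'\in\Sigma .
\]
In this section, $C$ denotes constants that depend only on $\chi$. The first lemma approximates $\Gamma_{E,t}$ by a vector whose support is known exactly.

\begin{lemma}\label{lem_5_1}
There are vectors $G_{E,t}\in{\rm dom}\,H$, measurable in $E\in\Sigma$, such that
\begin{enumerate}
\item[(1)] $G_{E,t}(y)=0$ unless $|\tau(y,E)-t|<\delta t$;
\item[(2)] $\Vert G_{E,t}\Vert^2+t^2\Vert(H-E)G_{E,t}\Vert^2\le Ct$ for all $E\in\Sigma$ and $t>0$;
\item[(3)] $t^{-1}\Vert G_{E,t}-\Gamma_{E,t}\Vert^2\to0$ as $t\to\infty$, for every $E\in\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y=\{y\mid|\tau(y,E)-t|<\delta t\}$ and $W=\{s\mid y(s)\in Y\}$. The set $Y$ is bounded, and $W$ is an interval contained in $(0,2t)$. Put
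\[
h_0(y)=-\frac it\,\chi'\Big(\frac{\tau(y,E)}t-1\Big)\phi(y).
\]
Let $h$ be the orthogonal projection of $h_0$, within $L^2(Y)$, onto the orthogonal complement of $\{\phi,\bar\phi\}$. Extend $h$ by zero. Let $u$ solve $(\ell-E)u=h$ with zero initial data, and define
\[
G_{E,t}=\frac{e^{-itE}}{i\sqrt{2\pi}}\,u .
\]
All these operations are measurable in $E$.

The two orthogonality relations mean that $\int h^\flat=\int\bar\kappa h^\flat=0$. By \eqref{c_402}, $u$ vanishes outside $Y$. This proves (1), and it shows that $u\in{\rm dom}\,H$ with $(H-E)u=h$. Moreover,
\[
\Vert h\Vert\le\Vert h_0\Vert\le Ct^{-1/2},\qquad
|u^\flat|\le2\Vert h^\flat\Vert_1\le2\sqrt{2t}\,\Vert h\Vert\le C .
\]
Since $|W|\le2t$, this proves (2).

Now fix $E$ and let $t\to\infty$. By Proposition \ref{prop_2_1} (4), the endpoints of $W$ are $(1\pm\delta)t+o(t)$, and $t\,h_0^\flat(t\sigma)\to-i\chi'(\sigma-1)$ uniformly in $\sigma$. Using also Proposition \ref{prop_2_1} (3), we see that the Gram matrix of $\phi,\bar\phi$ in $L^2(Y)$ is $2\delta t(I+o(1))$, and that
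\[
\langle h_0,\phi\rangle=\int h_0^\flat\to0,\qquad
\langle h_0,\bar\phi\rangle=\int\bar\kappa h_0^\flat\to0 .
\]
So $h-h_0$ is a combination of $\phi\one_Y$ and $\bar\phi\one_Y$ with coefficients $o(1/t)$. Hence $t\,h^\flat(t\sigma)\to-i\chi'(\sigma-1)$ uniformly as well. In \eqref{c_402} we then have $\alpha(t\sigma)\to\chi(\sigma-1)$ and $\beta(t\sigma)\to0$ uniformly. Therefore
\begin{equation}\label{c_501}
u^\flat(t\sigma)\to\chi(\sigma-1)\ \text{ uniformly},\qquad
t^{-1}\Vert G_{E,t}\Vert^2\to\Vert k\Vert_2^2 .
\end{equation}

Let $E'=E+\xi/t$, and let $(\alpha_p,\beta_p)$ correspond to $p(\cdot,E')$. By \eqref{c_401} and Proposition \ref{prop_2_1} (3),
\[
(\alpha_p,\beta_p)(t\sigma)\to\frac{(e^{i\xi\sigma},-e^{-i\xi\sigma})}{i\sqrt{2\pi w(E)}} .
\]
We have $\hat u(E')=\int u^\flat(\bar\kappa\alpha_p+\beta_p)\,ds$. The term containing $\bar\kappa$ is $o(t)$ by weak-$*$ convergence. Thus, locally uniformly in $\xi\in\R$,
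\[
t^{-1}\hat u(E')\to\frac i{\sqrt{2\pi w(E)}}\int\chi(\sigma-1)e^{-i\xi\sigma}\,d\sigma
=i\sqrt{\frac{2\pi}{w(E)}}\,e^{-i\xi}k(\xi).
\]

Extend $\mathsf FG_{E,t}$ by zero off $\Sigma$, and put $R_t(\xi)=t^{-1}e^{itE'}(\mathsf FG_{E,t})(E')$. Since $E$ is a Lebesgue point of $w$, the last limit shows that $R_t\to k$ in $L^2_{\rm loc}(\R)$. By (2), $R_t$ is bounded in $L^2(\R)$, so it converges weakly there. Hence
\[
t^{-1}\langle G_{E,t},\Gamma_{E,t}\rangle=\int R_t\,k\,d\xi\to\Vert k\Vert_2^2 .
\]
Together with \eqref{c_501} and $\Vert\Gamma_{E,t}\Vert^2\le t\Vert k\Vert_2^2$, this proves (3).
\end{proof}

The second lemma prevents the errors at different energies from adding coherently. Convolution with $tk(t\,\cdot)$ is the Fourier multiplier $\chi(\cdot/t)$. Let $M_t$ be its compression to $L^2(\Sigma)$, transferred to $\Hac$ by $\mathsf F$. Then
\begin{equation}\label{c_502}
0\le M_t\le1,\qquad M_t\to1\ \text{ strongly as }t\to\infty .
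\end{equation}

\begin{lemma}\label{lem_5_2}
Let $f\in\Hac$ and suppose that $F=\mathsf Ff$ is integrable. Then, with the supremum taken over Borel sets $S\subset\Sigma$,
\[
\lim_{t\to\infty}\sup_S\Big\Vert e^{-itH}M_t\one_S(H)f-\int_SF(E)\,G_{E,t}\,dE\Big\Vert=0 .
\]
\end{lemma}

\begin{proof}
By definition, $e^{-itH}M_t\one_S(H)f=\int_SF(E)\,\Gamma_{E,t}\,dE$. Put $e_E=\Gamma_{E,t}-G_{E,t}$, and fix $\varepsilon>0$. For $\mu$-almost every $E'$, the Cauchy--Schwarz inequality gives
\[
\Big|\int_SF(E)\hat e_E(E')\,dE\Big|^2\le\frac\pi{\varepsilon t}\int_\Sigma|F(E)|^2\big(1+\varepsilon^2t^2(E'-E)^2\big)|\hat e_E(E')|^2\,dE .
\]
Integrating against $d\mu(E')$, we get
\[
\Big\Vert\int_SF(E)e_E\,dE\Big\Vert^2\le\frac\pi\varepsilon\int_\Sigma|F|^2\,\frac{\Vert e_E\Vert^2}t\,dE+\pi\varepsilon\int_\Sigma|F|^2\,t\,\Vert(H-E)e_E\Vert^2\,dE .
\]
The right-hand side does not depend on $S$. The bound of Lemma \ref{lem_5_1} (2) also holds for $\Gamma_{E,t}$, because $k$ is a Schwartz function. So the second term is at most $C\varepsilon\Vert f\Vert^2$. The first term tends to zero by Lemma \ref{lem_5_1} (3) and dominated convergence. Since $\varepsilon$ is arbitrary, the lemma follows.
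\end{proof}

\subsection{Proof of \eqref{c_204} and \eqref{c_205}}

All terms in these inequalities are Lipschitz in $f$ on bounded sets, uniformly in $L$ and $t$. We may therefore assume that $\mathsf Ff$ is integrable. Put $\Pi=e^{itH}P_Le^{-itH}$. Below, $o(1)$ is uniform in $L$.

By Lemma \ref{lem_5_1} (1) and the monotonicity of the clock, $P_LG_{E,t}=G_{E,t}$ for $E\in\Sigma_+$, and $P_LG_{E,t}=0$ for $E\in\Sigma_-$. Hence Lemma \ref{lem_5_2} gives
\begin{equation}\label{c_503}
\Pi M_tf_+=M_tf_++o(1),\qquad \Pi M_tf_-=o(1).
\end{equation}
By \eqref{c_502} and \eqref{c_503},
\[
\langle\Pi f,M_tf_+\rangle=\langle M_tf,f_+\rangle+o(1)=\Vert f_+\Vert^2+o(1).
\]
Consequently,
\begin{equation}\label{c_504}
2\Vert f_+\Vert^2\le\Vert\Pi f\Vert^2+\Vert M_tf_+\Vert^2+o(1).
\end{equation}
Since $\Vert M_t\Vert\le1$, this gives the lower bound in \eqref{c_204}. The same argument for $1-\Pi$ and $f_-$ gives $\Vert(1-\Pi)f\Vert^2\ge\Vert f_-\Vert^2-o(1)$, which is the upper bound.

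Insert the upper bound into \eqref{c_504}, and use $(1-M_t)^2\le1-M_t^2$. We obtain
\[
\Vert f_+-M_tf_+\Vert^2\le\Vert f_+\Vert^2-\Vert M_tf_+\Vert^2\le\Vert f_0\Vert^2+o(1).
\]
On the other hand, \eqref{c_502} and \eqref{c_503} give
\[
\Pi f=\Pi M_tf+o(1)=M_tf_++\Pi M_tf_0+o(1).
\]
Thus $\Vert\Pi f-f_+\Vert\le2\Vert f_0\Vert+o(1)$, which is \eqref{c_205}. \hfill$\Box$

\section{Proof of results in Section \ref{section_2_3}}\label{section_6}

\subsection{Reduction to the half-line}

For $H$ on the line, put $H^0=H_-\oplus H_+$. The resolvents of $H$ and $H^0$ differ by an operator of finite rank. By the Kato--Birman theory \cite[Theorems XI.8 and XI.9]{RS}, there is a unitary operator $\Omega:\Hac(H)\to\Hac(H^0)$ such that $\Omega H=H^0\Omega$ and
\begin{equation}\label{c_601}
\Vert e^{-itH}f-e^{-itH^0}\Omega f\Vert\to0,\qquad f\in\Hac(H).
\end{equation}
The spectral measures of the two components of $\Omega f$ add up to $\nu_f$.

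\subsection{Proof of Theorem \ref{thm_2_2}}

First let $H$ act on the half-line, and let $f\in\Hac$. For $0<\delta<1/2$, put
\[
S_t=\{E\in\Sigma\mid\pi w(E)K_{vt}(E,E)>(1-2\delta)t\}.
\]
By \eqref{c_204} and Proposition \ref{prop_2_1} (4),
\begin{equation}\label{c_602}
\Vert P_{vt}e^{-itH}f\Vert^2\le\nu_f(S_t)+o(1).
\end{equation}

In case (J), we have $\int K_L(E,E)\,d\mu={\rm tr}\,P_L\le L$. Hence $|S_t|\le\pi v/(1-2\delta)$. The right-hand side of \eqref{c_206} is continuous in $v$ and tends to zero with $v$, because $\nu_f$ is finite and absolutely continuous. Letting $\delta\to0$ proves (1) in this case.

In case (S), let $V\ge-c$, and let $H_{\rm free}$ be the operator with $V=0$. Then
\[
\int\frac{K_L(E,E)}{E+c+1}\,d\mu(E)={\rm tr}\,P_L(H+c+1)^{-1}P_L\le{\rm tr}\,P_L(H_{\rm free}+1)^{-1}P_L\le\frac L2 .
\]
With $\delta=1/4$, this gives $|S_t\cap(-\infty,R]|\le\pi v(R+c+1)$ for $R>-c$. In \eqref{c_602}, let $t\to\infty$, then $v\to0$, and then $R\to\infty$. This proves (1).

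On the line, apply these results to the two components of $\Omega f$ and use \eqref{c_601}. For \eqref{c_206}, note that the union of two sets of measure at most $\pi v$ has measure at most $2\pi v$.

For (2), let $f'\ne0$ be the projection of $f$ onto $\Hac$. Then
\[
\Vert f'\Vert^2=\langle e^{-itH}f,e^{-itH}f'\rangle\le\Vert(1-P_{vt})e^{-itH}f\Vert\,\Vert f'\Vert+\Vert f\Vert\,\Vert P_{vt}e^{-itH}f'\Vert .
\]
By (1), there is $v>0$ such that $\Vert(1-P_{vt})e^{-itH}f\Vert\ge\Vert f'\Vert/2$ for all large $t$. This implies (2). \hfill$\Box$

\subsection{The clock and the density of states}

\begin{proposition}\label{prop_6_1}
Let $H$ be a bounded half-line Jacobi matrix, and suppose that $N_n\to N$ weakly along a subsequence. Along that subsequence, $\tau(n,\cdot)/n\to\pi N'$ in measure on $\Sigma$. Moreover, $\pi N'\ge1/(2a)$ almost everywhere on $\Sigma$, where $a=\sup_{n\ge1}a_n$.
\end{proposition}

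\begin{proof}
Fix $E\in\Sigma$ and write $\tau_n=\tau(n,E)$. We first show that, for each $\eta>0$,
\begin{equation}\label{c_603}
\log|p(n,E-i\eta)|\le(\eta+o(1))\tau_n .
\end{equation}
By \eqref{c_404}, $\log|A(s,\cdot)|$ is a nonnegative harmonic function in the lower half-plane. By its Herglotz representation, $\eta^{-1}\log|A(s,-i\eta)|$ is nonincreasing in $\eta$. It tends to $s$ as $\eta\to0$, because $A(s,\zeta)=1+is\zeta+O(\zeta^2)$. Hence
\[
|B(s,-i\eta)|\le|A(s,-i\eta)|\le e^{\eta s}.
\]
For $z=E-i\eta$, the solution corresponding to $(A,B)$ is
\[
u=\frac{q(\cdot,z)+m(E)p(\cdot,z)}{\sqrt{2\pi w(E)}}
=\frac{\psi(\cdot,z)+(m(E)-m(z))p(\cdot,z)}{\sqrt{2\pi w(E)}} .
\]
It satisfies $|u(n)|\le2e^{\eta\tau_n}|\phi(n)|\le2e^{\eta\tau_n}\sqrt{\tau_n}$. The sequence $\psi(\cdot,z)$ is bounded, and $\Im m(z)<0<\Im m(E)$. This proves \eqref{c_603}.

Next, for nonreal $z$, Green's identity gives
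\[
a_n|p(n+1,z)p(n,z)|\ge|\Im z|\sum_{j\le n}|p(j,z)|^2\ge|\Im z|\,|p(n,z)| .
\]
So $|p(n+1,z)|\ge|\Im z|/a$. The polynomial $p(n+1,\cdot)$ has degree $n$, and its zeros are distributed according to $N_n$. For $0<\eta'<\eta$, it follows that
\[
\frac1n\log|p(n+1,E-i\eta)|\ge\frac1n\log\frac{\eta'}a+\int_{\eta'}^\eta\int\frac{r\,dN_n(x)}{(x-E)^2+r^2}\,dr .
\]
Combine this with \eqref{c_603} and $\tau_{n+1}/\tau_n\to1$. Let $n\to\infty$ along the subsequence, and then let $\eta'\to0$. We get
\[
\liminf\frac{\tau_n}n\ge\frac1\eta\int_0^\eta\int\frac{r\,dN(x)}{(x-E)^2+r^2}\,dr .
\]
By Fatou's theorem on Poisson integrals, the right-hand side tends to $\pi N'(E)$ as $\eta\to0$, for almost every $E$. By Proposition \ref{prop_2_1} (4), the functions $\rho_n(E)=w(E)K_n(E,E)/n$ therefore satisfy
\begin{equation}\label{c_604}
\liminf\rho_n\ge N'\qquad\text{almost everywhere on }\Sigma .
\end{equation}

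The $j$th moments of $n^{-1}K_n(E,E)\,d\mu(E)$ and $N_n$ are $n^{-1}{\rm tr}\,P_nH^jP_n$ and $n^{-1}{\rm tr}\,(P_nHP_n)^j$. They differ by $O(1/n)$, so both measures tend to $N$. Let $S\subset\Sigma$ be a compact set that is null for the singular part of $N$. Then
\[
\limsup\int_S\rho_n\le N(S)=\int_SN' .
\]
By \eqref{c_604} and dominated convergence, $\int_S(N'-\rho_n)_+\to0$. Hence $\rho_n\to N'$ in $L^1(S)$. Such sets $S$ exhaust $\Sigma$ up to arbitrarily small measure. With Proposition \ref{prop_2_1} (4), this proves the first claim.

Finally, constancy of the Wronskian gives $a_n|\Im(\overline{\phi(n)}\phi(n+1))|=1/2$. So $|\phi(n)|^2+|\phi(n+1)|^2\ge1/a$, and $\liminf\tau_n/n\ge1/(2a)$. This proves the second claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm_2_3}}

We first record a consequence of \eqref{c_205} for bounded half-line Jacobi matrices. Let $f\in\Hac$ and $t_j\to\infty$. Suppose that $\tau(L_j,\cdot)/t_j\to h$ in measure on $\Sigma$ and that $\nu_f\{h=1\}=0$. Then
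\begin{equation}\label{c_605}
e^{it_jH}P_{L_j}e^{-it_jH}f\to\one_{\{h>1\}}(H)f .
\end{equation}
Indeed, the upper limits of $\Vert f_0\Vert^2$ and $\Vert f_+-\one_{\{h>1\}}(H)f\Vert^2$ are at most $\nu_f\{|h-1|\le2\delta\}$, and this tends to zero with $\delta$.

Let $H$ act on the half-line. Every subsequence of $(N_n)$ has a convergent subsequence. So (D) and Proposition \ref{prop_6_1} give $\tau(n,\cdot)/n\to\pi\rho$ in measure on $\Sigma$, with $1/(2a)\le\pi\rho<\infty$ almost everywhere. Thus $Q=(\pi\rho(H))^{-1}$ is bounded and injective on $\Hac$. Apply \eqref{c_605} with $L=vt$ and $h=\pi v\rho$. For all but countably many $v>0$, we obtain
\[
\one_{[0,v]}(X(t)/t)f\to\one_{[0,v]}(Q)f .
\]
Uniform approximation of $g$ by step functions proves (1).

On the line, let $Q_\pm$ be the operators just constructed for $H_\pm$, and put
\[
Q=\Omega^*\big((-Q_-)\oplus Q_+\big)\Omega .
\]
By \eqref{c_601}, $e^{itH}e^{-itH^0}\to\Omega^*$ strongly on $\Hac(H^0)$. So (1) follows from the half-line case and \eqref{c_601}. Part (3) follows from $\Omega H=H^0\Omega$.

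It remains to prove (2). The operator $e^{|X|}He^{-|X|}$ is bounded. Hence there is $c$ such that
\[
\Vert e^{|X|}e^{-itH}f\Vert\le e^{ct}\Vert e^{|X|}f\Vert
\]
for finitely supported $f$. Fix $R>\max(c,\Vert Q\Vert)$. For such $f$, it follows that
\begin{equation}\label{c_606}
t^{-1}\Vert(1-P_{Rt})Xe^{-itH}f\Vert\to0 .
\end{equation}
Since $[H,X]$ is bounded, $\Vert Xe^{-itH}f\Vert\le\Vert Xf\Vert+t\Vert[H,X]\Vert\,\Vert f\Vert$. Therefore \eqref{c_606} extends by approximation to all $f\in{\rm dom}\,X$.

Choose $g\in C_c(\R)$ with $g(x)=x$ on $[-R,R]$ and $|x-g(x)|\le|x|$ everywhere. By \eqref{c_606}, we have $t^{-1}X(t)f-g(X(t)/t)f\to0$. Since $g(Q)=Q$, part (2) follows from (1). \hfill$\Box$

\section{A complementary result}\label{section_7}

We finish by showing that (D) is necessary for part (1) of Theorem \ref{thm_2_3}.

\begin{proposition}\label{prop_7_1}
Let $H$ be a bounded half-line Jacobi matrix for which (D) fails. Then there are a unit vector $f\in\Hac$ and numbers $0<v_1<v_2$ such that, for every $v\in[v_1,v_2]$,
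\[
\liminf_{t\to\infty}\Vert P_{vt}e^{-itH}f\Vert=0,\qquad
\limsup_{t\to\infty}\Vert P_{vt}e^{-itH}f\Vert=1 .
\]
In particular, $g(X(t)/t)f$ does not converge for some $g\in C_c(\R)$.
\end{proposition}

\begin{proof}
There are limit points $N$ and $\tilde N$ of $(N_n)$, numbers $0<v_1<v_2$, and a set $S\subset\Sigma$ of positive measure on which
\[
\pi N'>1/v_1>1/v_2>\pi\tilde N' .
\]
Let $f$ be a unit vector in the range of $\one_S(H)$, and let $v\in[v_1,v_2]$. Use Proposition \ref{prop_6_1} and \eqref{c_605} with $L=n$ and $t=n/v$. Along the subsequence defining $N$, we have $h=\pi vN'>1$ on $S$, so the norm tends to $1$. Along the subsequence defining $\tilde N$, we have $h<1$ on $S$, so the norm tends to $0$. For the last assertion, take $0\le g\le1$ with $g=1$ on $[0,v_1]$ and $g=0$ on $[v_2,\infty)$.
\end{proof}

\end{document}
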